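\documentclass[11pt,draftclsnofoot,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage{algorithm,algpseudocode}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\Cfb}{C^{\mathrm{fb}}}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Feedback Capacity and Coding for the Binary Adder Channel with Many Users}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $K$-user binary adder channel with noiseless feedback is considered. Each user sends `$0$' or `$1$', and all terminals observe the integer sum. Without feedback the sum capacity is $\frac12\ln(\pi eK/2)+o(1)$ nats, while full cooperation would give $\ln(K+1)$. The sum capacity with feedback is shown to be
$$\Cfb_K=\frac12\ln\left(\frac{\pi e}{2}K\ln K\right)+o(1),\qquad K\to\infty .$$
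The gain from feedback is therefore unbounded, and equals $\frac12\ln\ln K+o(1)$. In the coding scheme, the users form teams, and each team labels a set of possible messages that is known to all terminals. Rotating the labelings coordinates the teams at no cost in rate. The converse bounds the output entropy at every block length. It also resolves the adaptive version of the coin-weighing problem of Erd\H{o}s and R\'enyi: identifying the counterfeits among $K$ coins with a spring scale takes $(2+o(1))K/\log_2K$ weighings, even if each weighing may depend on the earlier results. This is twice the counting bound.
\end{abstract}

\section{Introduction}\label{sec:intro}
When many transmitters share a medium, their signals add up. The simplest model of this effect is the binary adder channel, in which $K$ users each send a bit and the receiver sees the number of `$1$'s. The same model describes a spring scale that reports how many counterfeit coins lie on it.

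The output can take $K+1$ values, but independent inputs concentrate it on about $\sqrt K$ of them. Accordingly, the sum capacity without feedback is the entropy of the symmetric binomial distribution \cite{ChangWeldon,SheppOlkin},
\begin{equation}\label{eq:nofb}
C_K=\frac12\ln\frac{\pi eK}{2}+o(1),
\end{equation}
which is about half of the cooperative bound $\ln(K+1)$. Feedback lets the users correlate their inputs, and the question is how much of the missing half it recovers.

We show that the sum capacity with feedback is
\begin{equation}\label{eq:intro}
\Cfb_K=\frac12\ln\left(\frac{\pi e}{2}K\ln K\right)+o(1).
\end{equation}
In other words, feedback allows the users to multiply the variance of the output by $\ln K$, and asymptotically by no more.

For $K=2$, Gaarder and Wolf \cite{GaarderWolf} showed that feedback helps, and Willems \cite{Willems} proved that the Cover--Leung region \cite{CoverLeung} is the capacity region. His proof needs each user to be able to deduce the other inputs from the output, which fails for $K\geq3$. For general $K$ there is a multi-letter characterization \cite{Kramer03}, but to our knowledge even the coefficient of $\ln K$ had not been determined. The closest results concern the Gaussian multiple-access channel. There, Kramer \cite{Kramer02} obtained a gain of about $\frac12\ln\ln K$ with a linear scheme, which Sula, Gastpar and Kramer \cite{SGK} proved optimal for equal powers. That scheme sends real-valued estimation errors, so it does not apply to binary inputs.

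The question has an older counterpart in search theory. Erd\H{o}s and R\'enyi \cite{ErdosRenyi} proved that $(2-o(1))K/\log_2K$ weighings are needed to classify $K$ coins if all weighings are fixed in advance. Lindstr\"om \cite{Lindstrom} and Cantor and Mills \cite{CantorMills} matched this bound. For adaptive weighings, the best lower bound we know of is the counting bound $K/\log_2(K+1)$, and the same factor of two is missing when the number of counterfeits is given; see \cite{Aigner,Bshouty}. Our converse supplies this factor in both cases.

Our approach resembles the treatment of the run-length constrained erasure channel by Peled, Sabag and Permuter \cite{PSP}. They bound the entropy of the output process and then construct a scheme that attains the bound. In their scheme all terminals keep a set of possible messages, and the channel input is the label of the true message. Their key observation is that the rate depends only on the proportions of the labels, so the \emph{placement} of the labels is free and can be used to enforce a constraint. We use a similar freedom to enforce a constraint across users, namely that their codewords add up to a large signal.

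Several ingredients are borrowed. Sets of possible messages that the encoders can resolve before the decoder go back to \cite{GaarderWolf,CoverLeung}. Choosing correlated codewords from separate codebooks is due to Traskov and Kramer \cite{TraskovKramer} and Kang and Liu \cite{KangLiu}. Our random signatures are analyzed as in \cite{ErdosRenyi}. The converse starts from the dependence-balance principle of Hekstra and Willems \cite{HekstraWillems}, in its $K$-user form \cite{KramerGastpar,SGK}.

Section \ref{sec:def} fixes the notation and the model, and Section \ref{sec:main} states the results. The coding scheme is in Section \ref{sec:scheme} and the converse is in Section \ref{sec:upper}. Section \ref{sec:coins} treats coin weighing, and Section \ref{sec:future} lists what remains open. The lemmas behind the components of the scheme are proved in the appendices.

\section{Notations and Problem Definition}\label{sec:def}
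\subsection{Notations}
Information is measured in nats. We write $[K]=\{1,\ldots,K\}$ and $Y^t=(Y_1,\ldots,Y_t)$. Binary entropy is $H_2(\cdot)$, binary divergence is $D(\cdot\|\cdot)$, differential entropy is $h(\cdot)$ and Hamming distance is $d_H$. The entropy of the sum of $j$ independent fair bits is $h_j$. We use the standard bound
\begin{equation}\label{eq:maxent}
H(Y)\leq\frac12\ln\left(2\pi e\left(\Var(Y)+\tfrac1{12}\right)\right)
\end{equation}
for integer-valued $Y$ \cite{CoverThomas}.

\subsection{Problem Definition}
At time $t$, user $k\in[K]$ sends $X_{k,t}\in\{0,1\}$. The output $Y_t=\sum_kX_{k,t}$ is seen by the decoder and by all users before time $t+1$. The messages $M_1,\ldots,M_K$ are independent, and $M_k$ is uniform on a finite set $\mathcal M_k$.

\begin{definition}\label{def:code}
A \emph{feedback code} of length $T$ consists of encoding functions
\begin{equation}\label{eq:enc}
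X_{k,t}=f_{k,t}(M_k,Y^{t-1}),\qquad k\in[K],\ t\in[T],
\end{equation}
and a decoding function that maps $Y^T$ to an estimate of $(M_1,\ldots,M_K)$. Its \emph{sum rate} is $\frac1T\sum_k\ln|\mathcal M_k|$. A number $R$ is \emph{achievable} if there is a sequence of codes with $T\to\infty$ whose error probability tends to $0$ and whose sum rate has lower limit at least $R$. The \emph{feedback sum capacity} $\Cfb_K$ is the supremum of the achievable numbers.
\end{definition}

Time sharing over cyclic shifts of the users equalizes their rates, so the largest common rate is $\Cfb_K/K$.

\section{Main Results}\label{sec:main}
This section states the two theorems and outlines their proofs. Define
\begin{equation}\label{eq:U}
U_K=\max\left\{u\geq0:\ u\leq\tfrac12\ln\left(\pi e\left(Ku+\tfrac16\right)\right)\right\}.
\end{equation}

\begin{theorem}\label{thm:capacity}
For every $K$ we have $\Cfb_K\leq U_K$. As $K\to\infty$,
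\begin{equation}\label{eq:capacity}
\Cfb_K=U_K-o(1)=\frac12\ln\left(\frac{\pi e}{2}K\ln K\right)+o(1).
\end{equation}
In particular, $\Cfb_K-C_K=\frac12\ln\ln K+o(1)$.
\end{theorem}

The second theorem concerns $K$ coins of two known weights, genuine and counterfeit. A weighing returns the number of counterfeits in a chosen subset, and the subset may depend on all earlier results. Let $w(K)$ be the least number of weighings that always identifies the counterfeits. Let $w(K,d)$ be this number when exactly $d$ coins are known to be counterfeit.

\begin{theorem}\label{thm:coins}
For all $K$ and $1\leq d\leq K/2$,
\begin{equation}\label{eq:coins}
w(K)\geq\frac{K\ln2}{U_K},\qquad
w(K,d)\geq\frac{2\ln\binom Kd}{\ln\left(210\,d\ln(d+1)\right)} .
\end{equation}
Consequently $w(K)=(2+o(1))K/\log_2K$. If $d\to\infty$ and $d=o(K)$, then $w(K,d)=(2+o(1))\,d\ln(K/d)/\ln d$.
\end{theorem}

Theorem \ref{thm:capacity} follows from the chain
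\begin{equation}\label{eq:chain}
\frac12\ln\left(\frac{\pi e}{2}K\ln K\right)-o(1)
\stackrel{(a)}\leq\Cfb_K
\stackrel{(b)}\leq U_K
\stackrel{(c)}=\frac12\ln\left(\frac{\pi e}{2}K\ln K\right)+o(1).
\end{equation}
\begin{itemize}
\item Step (a) is the achievability result of Section \ref{sec:scheme}.
\item Step (b) is the converse of Section \ref{sec:upper}.
\item For step (c), note that the maximum in \eqref{eq:U} is attained with equality and that $U_K\to\infty$. Hence $2U_K-\ln U_K=\ln(\pi eK)+o(1)$. This gives $U_K\sim\frac12\ln K$, and substituting into $\ln U_K$ gives (c).
\end{itemize}

\section{Asymptotically Optimal Coding Scheme}\label{sec:scheme}
We first describe the scheme, which is summarized in Algorithm \ref{alg:scheme}. We then show that it can be carried out and decoded, and compute its rate.

\subsection{Coding Scheme}
To exceed \eqref{eq:nofb}, the output must make large swings that the decoder cannot predict. The users are divided into teams, each with its own codebook. A \emph{coordinator} encodes a message by choosing one codeword per team so that the codewords tend to swing together. It must then tell each team which codeword to send, without giving up rate.

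This is done with labelings. The coordinator and the team first send fresh messages slightly faster than the decoder can follow. The decoder is left with a set of possible messages, in which every sender can locate the true one. The coordinator then announces a rotation of the labeling of this set, chosen so that the label of the true message is the desired codeword index. When the decoder later learns that index, it also learns the true message. The announcement therefore does the work of resolving the set, which had to be done in any case.

\subsubsection{Parameters}
Fix an integer $g\geq4$ and a bounded random variable $\xi$ with mean $0$, variance $1$ and finite $h(\xi)$. In this section and the appendices, $K$ is sufficiently large, and $O(\cdot)$ and $o(\cdot)$ refer to $K\to\infty$ with $g$ and $\xi$ fixed. Set
\begin{gather*}
G=g^2,\qquad a=G-g-2,\qquad L=\left\lfloor\frac K{G+1}\right\rfloor,\qquad \bar h=h_g+\ln2,\\
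m=\left\lceil\frac{2L\bar h}{\ln L-\sqrt{\ln L}}\right\rceil,\qquad \eta=L^{-1/2},\qquad \gamma=H_2(4\eta)+4\eta g\ln2,\\
\rho=\frac{h_g-g(h_g-h_{g-1})}{G-1},\qquad \sigma^2=\left(1-\frac1g\right)\frac{\rho L\ln L}{4\bar h}.
\end{gather*}
By the choice of $m$,
\begin{equation}\label{eq:load}
\frac{L\bar h}{m}=\frac12\left(\ln L-\sqrt{\ln L}\right)-o(1).
\end{equation}
If $Z$ is the sum of $g$ fair bits, then $h_g-h_{g-1}$ is the mutual information between $Z$ and one of the bits. It equals $\mathbb E\,D(Z/g\|\frac12)\leq4\,\mathbb E(Z/g-\frac12)^2=1/g$. Therefore
\begin{equation}\label{eq:rho}
0<\frac{h_g-1}{G-1}\leq\rho\leq\frac{h_g}{G-1}<\ln2 .
\end{equation}

There are $L$ teams of $G-1$ users each, and $2L$ coordinators. Any remaining users are silent. A \emph{frame} is $m$ channel uses, and a \emph{block} is $n$ frames. The phrase ``with high probability'' (w.h.p.) refers to $n\to\infty$ with $K$ fixed.

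\subsubsection{Slots}
Each frame carries $2L$ \emph{slots}, with signatures $s_1,\ldots,s_{2L}\in\{0,1\}^m$. A user sends the bit $b$ in slot $i$ by transmitting $b\,s_i$ during the frame. Each of the slots $1,\ldots,L$ has $g$ senders, and each other slot has one. If $Z_i$ is the sum of the bits sent in slot $i$, the slots contribute
$$N=\sum_{i=1}^{2L}Z_is_i\in\mathbb Z^m$$
to the output. The \emph{nominal law} of $Z=(Z_1,\ldots,Z_{2L})$, and of $N$, is the law obtained when all the bits are independent and fair. Under it, $H(Z)=L\bar h$.

\begin{lemma}\label{lem:slots}
There are signatures and a function $\hat Z(\cdot)$ such that $\Pr(\hat Z(N)\neq Z)\leq\eta$ under the nominal law.
\end{lemma}
The proof is in Appendix \ref{app:slots}. We fix such signatures from now on.

\subsubsection{Sessions and sets of possible messages}
A \emph{session} occupies a slot $i\leq L$ for one block. Its $G$ participants are the members of team $i$ and one coordinator. Each participant has a fresh message with $\lfloor e^{nr}\rfloor$ values, where
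$$r=\frac{h_g+\rho}{G}-3\gamma .$$
Participant $k$ has a codebook of independent fair bits $c_{k,\tau}(\mu_k)$, one for each frame $\tau\in[n]$ and each message value $\mu_k$. For each frame, a uniformly random $g$-subset $\mathcal A_\tau\subseteq[G]$ is \emph{active}. The codebooks and the active sets are drawn independently for every session and are known to all terminals. The active participants send their code bits in the slot, so the message tuple $\mu=(\mu_1,\ldots,\mu_G)$ produces the slot sums
$$z_\tau(\mu)=\sum_{k\in\mathcal A_\tau}c_{k,\tau}(\mu_k),\qquad\tau\in[n].$$
Let $\hat z$ be the sequence of estimates of these sums obtained from Lemma \ref{lem:slots}. The \emph{set of possible messages} of the session is
\begin{equation}\label{eq:list}
\hat{\mathcal M}=\{\mu:\ d_H(z(\mu),\hat z)\leq2\eta n\}.
\end{equation}

\begin{lemma}\label{lem:session}
Let $\mu^*$ be the true tuple of a session. W.h.p., at most $e^{n\rho}$ tuples $\mu$ satisfy $d_H(z(\mu),z(\mu^*))\leq4\eta n$, and each of them other than $\mu^*$ differs from $\mu^*$ in all $G$ coordinates.
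\end{lemma}
The proof is in Appendix \ref{app:session}.

\subsubsection{Labelings}
Let $\Lambda=\lceil e^{n\rho}\rceil$. Number the elements of $\hat{\mathcal M}$ as $0,1,2,\ldots$ in lexicographic order, and let $p(\mu)$ be the number of $\mu$. The \emph{labeling with offset} $\theta\in\mathbb Z_\Lambda$ is
\begin{equation}\label{eq:label}
\ell_\theta(\mu)=p(\mu)+\theta\pmod\Lambda .
\end{equation}
If $|\hat{\mathcal M}|\leq\Lambda$, every $\ell_\theta$ is one-to-one. For every desired label $u$, exactly one offset gives $\ell_\theta(\mu^*)=u$.

The offset for team $i$ is announced in slot $L+i$ during one block. By the Gilbert--Varshamov bound, there is a binary code of length $n$ with minimum distance greater than $4\eta n$ and at least $e^{n(\ln2-\gamma)}$ words. The coordinator uses it to encode $\theta$ together with a fresh \emph{side message} that has $\lfloor e^{n(\ln2-\gamma)}/\Lambda\rfloor$ values. Before sending the word, it adds modulo $2$ a fresh uniform dither known to all terminals.

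\subsubsection{Joint transmission}
In every frame at least $G-1-g=a+1$ members of each team are inactive in its session. If the team has agreed on a number $v\leq a+1$, it can add $v$ to the output by letting its first $v$ inactive members send `$1$'. During a block the team can therefore send any agreed word in $\mathcal V^n$, where $\mathcal V=\{0,1,a,a+1\}^m$.

We now specify the target law of the teams' frames $V=(V_1,\ldots,V_L)\in\mathcal V^L$. The $m$ channel uses are independent and identically distributed. In each of them, let
$$S=\lfloor L/2+\sigma\xi\rfloor .$$
Since $\xi$ is bounded and $\sigma=o(L)$, we have $0<S<L$. Let $(\alpha_1,\ldots,\alpha_L)$ be uniform among the binary vectors of weight $S$, and let $\alpha'_1,\ldots,\alpha'_L$ be independent fair bits. Team $i$ sends $a\alpha_i+\alpha'_i$. With $N$ nominal and independent of $V$, put
\begin{equation}\label{eq:I0}
\mathbf Y=\sum_{i=1}^LV_i+N,\qquad I_0=I(V;\mathbf Y)=H(\mathbf Y)-H(N).
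\end{equation}

\begin{lemma}\label{lem:joint}
We have $I_0>0$ and
\begin{equation}\label{eq:HY}
H(\mathbf Y)/m\geq\ln(a\sigma)+h(\xi)-o(1).
\end{equation}
For every $0<R_0<I_0$ and every $n$, there are codebooks $v_i:\mathbb Z_\Lambda\to\mathcal V^n$ and maps $u_i:[\lfloor e^{nR_0}\rfloor]\to\mathbb Z_\Lambda$, $i\in[L]$, with the following property. A uniform message $W$ can be decoded w.h.p.\ from $\sum_iv_i(u_i(W))+N^n$, where $N^n$ consists of $n$ independent nominal frames and is independent of $W$.
\end{lemma}
The proof is in Appendix \ref{app:joint}.

\subsubsection{Schedule}
The scheme runs $B$ overlapping rounds in $B+2L$ blocks. Round $j\in[B]$ is led by coordinator $j\bmod2L$ and is given in Algorithm \ref{alg:scheme}. Thus, in block $b$, slot $i$ is assigned to coordinator $(b-i+1)\bmod 2L$, and no user is in two slots at once.

Near the beginning and the end, some slots belong to no round. Their senders fill them with fresh fair bits known to all terminals. There is no joint transmission in the first $2L$ blocks.

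\begin{algorithm}
\caption{Round $j$ of the coding scheme}\label{alg:scheme}
\begin{algorithmic}
\State The coordinator takes a fresh message $W_j$ and computes $u_1(W_j),\ldots,u_L(W_j)$.
\For{$i=1,\ldots,L$} \Comment{Block $j+i-1$, slot $i$}
  \State The coordinator and team $i$ hold a session with true tuple $\mu^*_{j,i}$.
  \State All terminals compute its set of possible messages.
\EndFor
\For{$i=1,\ldots,L$} \Comment{Block $j+L+i-1$, slot $L+i$}
  \State The coordinator announces the offset $\theta_{j,i}$ with $\ell_{\theta_{j,i}}(\mu^*_{j,i})=u_i(W_j)$, and a side message.
\EndFor
\State Each team $i$ sends $v_i\big(\ell_{\theta_{j,i}}(\mu^*_{j,i})\big)$. \Comment{Block $j+2L$}
\State The decoder finds $W_j$, and then each $\mu^*_{j,i}$ as the possible message with label $u_i(W_j)$.
\end{algorithmic}
\end{algorithm}

At the end of every block, all terminals perform the same computation. They decode the joint transmission and subtract it, which leaves $N^n$. They apply $\hat Z$ to each frame. They then form the sets \eqref{eq:list} and decode the announcements.

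\subsection{Feasibility of the Scheme}
\begin{lemma}\label{lem:feasible}
For fixed $K$, $B$ and $0<R_0<I_0$, the decoder recovers all the messages w.h.p.
\end{lemma}
\begin{proof}
Consider an ideal run in which a genie gives every terminal the true $N^n$ after each block, gives the participants of each session its true tuple, and gives each team the index $u_i(W_j)$. If a true tuple is not in its set of possible messages, the offset is set to $0$.

In the ideal run, the vectors $Z$ in the frames of a block are independent and nominal. They are also independent of the message $W_j$ that is jointly transmitted in that block. This holds because every session uses fresh codebooks and every announcement uses a fresh dither. The following events therefore hold w.h.p.\ in all of the finitely many blocks:
\begin{enumerate}
\item The joint transmission is decoded correctly, by Lemma \ref{lem:joint}.
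\item $\hat Z\neq Z$ in at most $2\eta n$ frames, by Lemma \ref{lem:slots} and the law of large numbers.
\item The conclusion of Lemma \ref{lem:session} holds for every session.
\end{enumerate}

Assume these events. By 1), all terminals can compute $N^n$ themselves. By 2), every announcement is decoded correctly. Also by 2), the true tuple $\mu^*$ of a session lies in $\hat{\mathcal M}$, and every $\mu\in\hat{\mathcal M}$ satisfies $d_H(z(\mu),z(\mu^*))\leq4\eta n$.

By 3), $|\hat{\mathcal M}|\leq\Lambda$, and each participant can identify $\mu^*$ as the only element of $\hat{\mathcal M}$ that agrees with its own message. The coordinator can thus compute the offset, and each member of team $i$ can compute the label $u_i(W_j)$.

By induction on the blocks, the real run coincides with the ideal one. The decoder obtains all the $W_j$ and all the side messages. Since the labelings are one-to-one, it also obtains all the $\mu^*_{j,i}$.
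\end{proof}

Some fixed choice of the public randomness has error probability at most the average, so we obtain codes as in Definition \ref{def:code}.

The errors can be removed by allowing variable length. Every user can compute the decoder's estimate. In one extra channel use, a user sends `$1$' if its own message was decoded wrongly. If the output is not $0$, the users resend their messages uncoded, one after another. The relative increase in the expected length tends to $0$.

\subsection{Rate Analysis}
\begin{lemma}\label{lem:rate}
Let $\lambda_g=\left(1-\frac1g\right)\frac{a^2\rho}{(G+1)\bar h}$. Then
\begin{equation}\label{eq:rate}
\Cfb_K\geq h(\xi)+\frac12\ln\frac{\lambda_gK\ln K}{4}-o(1).
\end{equation}
\end{lemma}
\begin{proof}
A round carries $L$ session tuples, $L$ side messages and one message $W_j$. Let $n\to\infty$, then $B\to\infty$ and $R_0\to I_0$. This gives
\begin{align*}
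m\,\Cfb_K&\geq LGr+L(\ln2-\gamma-\rho)+I_0\\
&\stackrel{(a)}=L\bar h-(3G+1)L\gamma+H(\mathbf Y)-H(N)\\
&\stackrel{(b)}\geq H(\mathbf Y)-o(m)\\
&\stackrel{(c)}\geq m\left(\ln(a\sigma)+h(\xi)-o(1)\right),
\end{align*}
where
\begin{itemize}
\item[(a)] uses the definition of $r$ and \eqref{eq:I0}. The rate $\rho$ spent on an offset cancels the excess rate $\rho$ of its session.
\item[(b)] uses $H(N)\leq H(Z)=L\bar h$ and $L\gamma/m=O(L^{-1/2}\ln^2L)$.
\item[(c)] is \eqref{eq:HY}.
\end{itemize}
Finally, $a^2\sigma^2=(1+o(1))\lambda_gK\ln K/4$.
\end{proof}

By \eqref{eq:rho},
$$\lambda_g\geq\left(1-\frac1g\right)\frac{(G-g-2)^2}{G^2-1}\cdot\frac{h_g-1}{h_g+\ln2}.$$
The right side tends to $1$ as $g\to\infty$, because $h_g\to\infty$. Truncated and rescaled Gaussian variables have $h(\xi)$ arbitrarily close to $\frac12\ln(2\pi e)$. Since \eqref{eq:rate} holds for every fixed $g$ and $\xi$, step (a) of \eqref{eq:chain} follows.

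\section{Upper Bound}\label{sec:upper}
The converse rests on the fact that a sum with a large variance reveals a good deal about its individual terms. The total that can be revealed about the individual users is limited, and so the average variance is limited too.

\begin{lemma}\label{lem:var}
Let $X_1,\ldots,X_K$ be binary with an arbitrary joint law. Put $Y=\sum_kX_k$ and $\iota=\sum_kI(X_k;Y)$. Then $\Var(Y)\leq K\iota/2$. If $Y\leq d$ almost surely, then also $\Var(Y)\leq4d\,\iota$.
\end{lemma}
\begin{proof}
Let $p_k=\Pr(X_k=1)$ and $q_k=\Pr(X_k=1\mid Y)$. Since $\sum_kq_k=\mathbb E[Y\mid Y]=Y$, we have
$$Y-\mathbb EY=\sum_k(q_k-p_k),\q\iota=\sum_k\mathbb E\,D(q_k\|p_k).$$
The Cauchy--Schwarz and Pinsker inequalities give
$$(Y-\mathbb EY)^2\leq K\sum_k(q_k-p_k)^2\leq\frac K2\sum_kD(q_k\|p_k).$$
If $Y\leq d$, the Hellinger bound $(\sqrt q-\sqrt p)^2\leq D(q\|p)$ gives
\begin{align*}
(Y-\mathbb EY)^2&\leq\sum_k(\sqrt{q_k}+\sqrt{p_k})^2\sum_k(\sqrt{q_k}-\sqrt{p_k})^2\\
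&\leq2(Y+\mathbb EY)\sum_kD(q_k\|p_k)\leq4d\sum_kD(q_k\|p_k).
\end{align*}
Taking expectations proves both claims.
\end{proof}

\begin{lemma}\label{lem:entropy}
Let $M_1,\ldots,M_K$ have an arbitrary joint law, and let the inputs be given by \eqref{eq:enc}. Then
\begin{equation}\label{eq:entropy}
\frac{H(Y^T)}T\leq\frac12\ln\left(2\pi e\left(\frac\kappa T\sum_{k=1}^KI(M_k;Y^T)+\frac1{12}\right)\right)
\end{equation}
with $\kappa=K/2$. If $Y_t\leq d$ almost surely for all $t$, then \eqref{eq:entropy} also holds with $\kappa=4d$.
\end{lemma}
\begin{proof}
The function $\psi(v)=\frac12\ln(2\pi e(v+\frac1{12}))$ is increasing and concave. We have
\begin{align*}
\frac{H(Y^T)}T&=\frac1T\sum_tH(Y_t\mid Y^{t-1})\\
&\stackrel{(a)}\leq\psi\Big(\frac1T\sum_t\mathbb E\Var(Y_t\mid Y^{t-1})\Big)\\
&\stackrel{(b)}\leq\psi\Big(\frac\kappa T\sum_t\sum_kI(X_{k,t};Y_t\mid Y^{t-1})\Big)\\
&\stackrel{(c)}\leq\psi\Big(\frac\kappa T\sum_k\sum_tI(M_k;Y_t\mid Y^{t-1})\Big),
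\end{align*}
where
\begin{itemize}
\item[(a)] applies \eqref{eq:maxent} for each value of $Y^{t-1}$, and then Jensen's inequality.
\item[(b)] applies Lemma \ref{lem:var} for each value of $Y^{t-1}$.
\item[(c)] holds because $X_{k,t}$ is a function of $(M_k,Y^{t-1})$.
\end{itemize}
By the chain rule, the last inner sum is $I(M_k;Y^T)$.
\end{proof}

\begin{proof}[Proof of step (b) of \eqref{eq:chain}]
For independent messages,
$$\sum_kI(M_k;Y^T)\leq\sum_kI(M_k;Y^T\mid M_1,\ldots,M_{k-1})=H(Y^T).$$
This is the dependence balance. By Lemma \ref{lem:entropy}, $u=H(Y^T)/T$ satisfies the inequality in \eqref{eq:U}. Hence, for every $T$,
\begin{equation}\label{eq:finite}
H(Y^T)\leq TU_K .
\end{equation}
If the error probability is $P_e$, Fano's inequality gives $(1-P_e)\sum_k\ln|\mathcal M_k|\leq TU_K+\ln2$. Therefore $\Cfb_K\leq U_K$.
\end{proof}

This completes the proof of Theorem \ref{thm:capacity}.

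\section{Does Adaptivity Help in Coin Weighing?}\label{sec:coins}
The bounds of Section \ref{sec:upper} hold at every length. They therefore apply to weighing strategies, in which each user has a single bit and the length is smaller than the number of users. They show that adaptivity does not change the leading term of $w(K)$.

\begin{proof}[Proof of Theorem \ref{thm:coins}]
Let $M_k=1$ if coin $k$ is counterfeit, and $M_k=0$ otherwise. Take a strategy with at most $T$ weighings, and pad it with empty weighings to length $T$. Put $X_{k,t}=M_k$ if coin $k$ is on the scale at time $t$, and $X_{k,t}=0$ otherwise. The weighed set is a function of $Y^{t-1}$, so these inputs have the form \eqref{eq:enc}. The strategy identifies the counterfeits, so $H(Y^T)=H(M_1,\ldots,M_K)$.

For $w(K)$, let the $M_k$ be independent fair bits. Then \eqref{eq:finite} gives $K\ln2\leq TU_K$.

For $w(K,d)$, let the set of counterfeits be uniform among the $d$-subsets. Then $H(Y^T)=\ln\binom Kd$, and since $K/d\geq2$,
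$$\sum_kI(M_k;Y^T)\leq KH_2(d/K)\leq d\ln\frac{eK}d\leq3d\ln\frac Kd\leq3H(Y^T)\leq3T\ln(d+1).$$
Lemma \ref{lem:entropy} with $\kappa=4d$ now gives
$$\frac1T\ln\binom Kd\leq\frac12\ln\left(2\pi e\left(12d\ln(d+1)+\tfrac1{12}\right)\right)\leq\frac12\ln\left(210\,d\ln(d+1)\right).$$
This proves \eqref{eq:coins}.

The matching upper bounds are known. There are nonadaptive strategies with $(2+o(1))K/\log_2K$ weighings \cite{Lindstrom,CantorMills}. For $d\to\infty$ with $d=o(K)$, there is an adaptive strategy with $(2+o(1))\,d\ln(K/d)/\ln d$ weighings \cite{Bshouty}. The asymptotic formulas follow because $U_K\sim\frac12\ln K$ and $\binom Kd\geq(K/d)^d$.
\end{proof}

\section{Future Research}\label{sec:future}
Theorem \ref{thm:capacity} is asymptotic. It does not give $\Cfb_K$ exactly for any fixed $K\geq3$. The factor $\lambda_g$ approaches $1$ only logarithmically in $g$, so the scheme needs a very large $K$ to improve on \eqref{eq:nofb}. Schemes with a substantial gain for moderate $K$ would be of interest, and so would fixed-length codes that attain \eqref{eq:capacity} with zero error.

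For coin weighing, the second-order term remains open. Our bound is $w(K)\geq2K/(\log_2K+\log_2\ln K+O(1))$. The term $\log_2\ln K$ cannot be removed for general feedback codes, by Theorem \ref{thm:capacity}. Our scheme uses long messages, however, and we do not know whether an adaptive weighing strategy can obtain this gain.

\appendices
\section{Existence of the Signatures}\label{app:slots}
\begin{proof}[Proof of Lemma \ref{lem:slots}]
Let $P$ be the nominal law of $Z$, and put $\mathcal Z=\{z:P(z)\geq e^{-L\bar h-m}\}$. Then $|\mathcal Z|\leq e^{L\bar h+m}$. The variable $-\ln P(Z)$ has mean $L\bar h$ and variance $O(L)$, so Chebyshev's inequality gives
$$\Pr(Z\notin\mathcal Z)=O(L/m^2)=O(\ln^2L/L).$$

Choose all entries of the signatures as independent fair bits. Let $\hat Z(N)$ be any $z\in\mathcal Z$ with $\sum_iz_is_i=N$, if one exists. We use the Erd\H{o}s--Littlewood--Offord inequality \cite{Erdos45}: a linear combination of $w$ independent fair bits with nonzero real coefficients takes any given value with probability at most $2^{-w}\binom w{\lfloor w/2\rfloor}\leq\min(\frac12,w^{-1/2})$. Hence, if $d_H(z,z')=w\geq1$,
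$$\Pr\Big(\sum_i(z_i-z'_i)s_i=0\Big)\leq\min\left(2^{-m},w^{-m/2}\right).$$

Fix $z\in\mathcal Z$, and put $w_0=\lceil L/\ln^3L\rceil$. At most $(2L(g+1))^{w_0}=e^{o(m)}$ vectors lie within distance $w_0$ of $z$. The probability that one of them, other than $z$, gives the same $N$ is at most $2^{-m}e^{o(m)}$. For the remaining vectors of $\mathcal Z$, by \eqref{eq:load}, this probability is at most
$$e^{L\bar h+m}w_0^{-m/2}\leq\exp\left(m\left(1-\tfrac12\sqrt{\ln L}+\tfrac32\ln\ln L\right)\right)\leq e^{-m}.$$
The error probability averaged over the signatures is thus $O(\ln^2L/L)\leq\eta$, and some choice of signatures does at least as well.
\end{proof}

\section{The Set of Possible Messages}\label{app:session}
\begin{proof}[Proof of Lemma \ref{lem:session}]
Let $b_1,\ldots,b_G$ be independent fair bits, and let $\mathcal A$ be an independent uniform $g$-subset of $[G]$. Put
$$\Sigma_j=\sum_{k\in\mathcal A\cap[j]}b_k,\qquad\phi_j=H(\Sigma_j\mid\mathcal A).$$
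By symmetry, $\phi_j-\phi_{j-1}=I(b_j;\Sigma_j\mid\mathcal A)=I(b_1;\Sigma_j\mid\mathcal A)$. This is nonincreasing in $j$ by data processing. Since $\phi_0=0$, the ratio $\phi_j/j$ is also nonincreasing. Moreover, $\phi_G=h_g$ and $\phi_{G-1}=h_g-\frac gG(h_g-h_{g-1})$. By the definition of $\rho$,
\begin{equation}\label{eq:phi}
\frac{\phi_j}j\geq\frac{\phi_{G-1}}{G-1}=\frac{h_g+\rho}G=r+3\gamma,\qquad1\leq j\leq G-1 .
\end{equation}

Condition on $\mu^*$, its codewords and the active sets. For a nonempty $J\subseteq[G]$, let $P_\tau^J$ be the probability that $|J\cap\mathcal A_\tau|$ new fair bits sum to $\sum_{k\in J\cap\mathcal A_\tau}c_{k,\tau}(\mu^*_k)$. Then $P_\tau^J\geq2^{-g}$. Before conditioning, the variables $-\ln P_\tau^J$, $\tau\in[n]$, are i.i.d.\ with mean $\phi_{|J|}$. So, w.h.p.,
\begin{equation}\label{eq:typ}
\prod_{\tau=1}^nP^J_\tau\leq e^{-n(\phi_{|J|}-\gamma)}\qquad\text{for all nonempty }J .
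\end{equation}

Assume \eqref{eq:typ}, and let $\mu$ differ from $\mu^*$ exactly in the coordinates of $J$. Its codewords in these coordinates are independent of the conditioning. If $d_H(z(\mu),z(\mu^*))\leq4\eta n$, then the two sequences agree outside some set $E$ of $\lfloor4\eta n\rfloor$ frames. The probability of this is at most
$$\sum_E\prod_{\tau\notin E}P^J_\tau\leq e^{nH_2(4\eta)}\,2^{4\eta ng}\prod_{\tau=1}^nP^J_\tau\leq e^{-n(\phi_{|J|}-2\gamma)}.$$
The expected number of such $\mu$ is therefore at most $e^{n(|J|r-\phi_{|J|}+2\gamma)}$. For $J\neq[G]$ this is at most $e^{-n\gamma}$, by \eqref{eq:phi}. For $J=[G]$ it equals $e^{n(\rho-(3G-2)\gamma)}$. Markov's inequality gives both claims.
\end{proof}

\section{The Code for the Joint Transmission}\label{app:joint}
We prove Lemma \ref{lem:joint} in two steps. The first estimates the relevant entropies, and the second builds the code by random binning, in the manner of \cite{YAG}. Define
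$$\Delta=L\ln|\mathcal V|-H(V),$$
which is the divergence of the target law from the uniform law.

\begin{lemma}\label{lem:budget}
Inequality \eqref{eq:HY} holds, $I_0>0$, and $\Delta+I_0\leq L\rho$.
\end{lemma}
\begin{proof}
A distribution on a unit interval has differential entropy at most $0$. Hence
\begin{equation}\label{eq:HS}
H(S)\geq h(L/2+\sigma\xi)=\ln\sigma+h(\xi)\geq\tfrac12\ln(2L),
\end{equation}
where the last step holds because $\sigma^2/L\to\infty$.

Let $S'=\sum_i\alpha'_i$. In one channel use the teams contribute $aS+S'$, which determines $S'\bmod a$. Since $N$ is independent of $V$,
$$H(\mathbf Y)/m\geq H(aS+S')\geq H(S'\bmod a)+H(aS+S'\mid S')=\ln a-o(1)+H(S).$$
Here we used that $S'\bmod a$ is an aperiodic random walk on $\mathbb Z_a$ after $L$ steps, so its law tends to the uniform law. Together with \eqref{eq:HS}, this proves \eqref{eq:HY}. In particular, $H(\mathbf Y)\geq\frac m2\ln L>L\bar h\geq H(N)$, so $I_0>0$.

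Each coordinate of $\mathbf Y$ has variance $O(L\ln L)$. By \eqref{eq:maxent},
$$H(\mathbf Y)/m\leq\tfrac12\ln L+\tfrac12\ln\ln L+O(1).$$
By Lemma \ref{lem:slots} and Fano's inequality,
$$H(N)\geq L\bar h-\ln2-2\eta L\ln(g+1)=L\bar h-o(m).$$
With \eqref{eq:load}, these two bounds give
\begin{equation}\label{eq:Ismall}
I_0/m=O(\sqrt{\ln L}).
\end{equation}

For $0<s<L$ we have the standard estimate $\binom Ls\geq e^{LH_2(s/L)}/\sqrt{2L}$ \cite{CoverThomas}. Using it and \eqref{eq:HS},
$$\frac\Delta m=L\ln2-H(S)-\mathbb E\ln\binom LS\leq L\,\mathbb E\left[\ln2-H_2(S/L)\right].$$
Since $\xi$ is bounded, $S/L\to\frac12$ uniformly. Also $\ln2-H_2(\frac12+x)=2x^2+O(x^4)$. Therefore
$$\frac\Delta m\leq(2+o(1))\frac{\sigma^2}L=\left(1-\frac1g+o(1)\right)\frac{\rho\ln L}{2\bar h}.$$
By \eqref{eq:load}, $L\rho/m=(1-o(1))\frac{\rho\ln L}{2\bar h}$. Together with \eqref{eq:Ismall}, this gives $\Delta+I_0\leq L\rho$.
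\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:joint}]
It remains to construct the code. The law of $(V,\mathbf Y)$ is invariant under permutations of the teams. Hence the terms $H(V_i\mid V_1,\ldots,V_{i-1},\mathbf Y)$ are nonincreasing in $i$. Their sum is $H(V\mid\mathbf Y)$, and for $J\subseteq[L]$ the last $|J|$ of them sum to $H(V_J\mid V_{J^c},\mathbf Y)$. It follows that
\begin{equation}\label{eq:sw}
H(V_J\mid V_{J^c},\mathbf Y)\leq\frac{|J|}LH(V\mid\mathbf Y).
\end{equation}
Choose $\epsilon>0$ with $R_0<I_0-(L+2)\epsilon$, and set $\beta=H(V\mid\mathbf Y)/L+\epsilon$.

Let $(V^n,\mathbf Y^n)$ consist of $n$ independent copies of $(V,\mathbf Y)$. For each team independently, assign every word of $\mathcal V^n$ to one of $\lceil e^{n\beta}\rceil$ bins, independently and uniformly. Let $F_i$ be the bin of $V_i^n$, and put $F=(F_1,\ldots,F_L)$. Let $P$ denote probability mass functions given the bin assignment. The following three events hold w.h.p.
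\begin{enumerate}
\item \emph{$V^n$ is decoded correctly from $(F,\mathbf Y^n)$.} The Slepian--Wolf theorem for several sources \cite{Cover75} states that random binning at rate $\beta$ per source has vanishing error probability if $|J|\beta>H(V_J\mid V_{J^c},\mathbf Y)$ for every nonempty $J$. This condition follows from \eqref{eq:sw}.

\item \emph{Each bin $F_i$ contains at most $\Lambda$ words.} Its expected size is at most $1+e^{n(\ln|\mathcal V|-\beta)}$. By Lemma \ref{lem:budget},
$$\ln|\mathcal V|-\beta=(\Delta+I_0)/L-\epsilon\leq\rho-\epsilon,$$
so Markov's inequality applies.

\item \emph{$P(V^n\mid F)\leq e^{-n(I_0-(L+2)\epsilon)}$.} By the law of large numbers, $P(V^n)\leq e^{-n(H(V)-\epsilon)}$ w.h.p. Since $F$ has at most $\lceil e^{n\beta}\rceil^L$ values, $P(F)\geq e^{-n(L\beta+\epsilon)}$ w.h.p. Now use $P(V^n\mid F)=P(V^n)/P(F)$.
\end{enumerate}

For each $n$ we can therefore fix a bin assignment and a value $f$ such that, conditioned on $F=f$, all three events hold w.h.p. For large $n$ each bin $f_i$ then has at most $\Lambda$ words. Let $v_i$ enumerate the bin $f_i$, repeating words if necessary.

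For each of the $\lfloor e^{nR_0}\rfloor$ messages, independently draw a tuple of words from the law of $V^n$ given $F=f$. Let $u_i$ map the message to an index of the $i$th word of its tuple. Since $F$ is a function of $V^n$, conditioning on it does not affect $N^n$. So the transmitted tuple and the output have the law of $(V^n,\mathbf Y^n)$ given $F=f$.

By 1), the tuple is decoded correctly w.h.p. On the event 3), the probability that another message has the same tuple is at most $e^{nR_0}e^{-n(I_0-(L+2)\epsilon)}$, which tends to $0$. Thus $W$ is decoded w.h.p.\ on average over the draws, and hence for some fixed draw.
\end{proof}

\end{document}
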